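# The planar Wulff droplet beyond large deviations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the fine structure of the Wulff droplet in the planar random-cluster model, for every $q\ge1$ and every non-critical $p$. In the subcritical phase we find exact asymptotics for the probability that the outermost circuit around the origin encloses area $N$. We identify the Gaussian fluctuations of this circuit around the Wulff shape and its local scaling limit. We prove Hammond's conjecture that its maximum facet length and maximum local roughness concentrate, and we compute both constants. In the supercritical phase, including Bernoulli percolation, we prove that the cluster of the origin has exactly $N$ vertices with probability asymptotic to $cN^{-1/4}e^{-a\sqrt N}$. This establishes the cluster-number exponent $5/4$ predicted by Lubensky and McKane.

## 1. Results

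Fix $q\ge1$ and $0<p<p_c(q)=\sqrt q/(1+\sqrt q)$, and let $\phi$ be the random-cluster measure on $\mathbb Z^2$. Its planar dual $\phi^*$ is supercritical, and every nontrivial supercritical model arises in this way. The inverse correlation length and the Wulff shape are
$$\xi(x)=-\lim_{k\to\infty}k^{-1}\log\phi(0\leftrightarrow\lfloor kx\rfloor),\qquad K=\{t:\ t\cdot x\le\xi(x)\text{ for all }x\}.$$

Write $x^\perp$ for $x$ rotated by $\pi/2$. Put $\nu(\theta)=(\cos\theta,\sin\theta)$, $\tau=\nu^\perp$ and $\xi(\theta)=\xi(\nu(\theta))$. Let $\gamma(\theta)$ be the point of $\partial K$ with outer normal $\nu(\theta)$, and let $\rho=\xi+\xi''$ be the radius of curvature there. Thus $\gamma'=\rho\tau$, $\gamma\cdot\nu=\xi$ and $\int\rho\xi=2|K|$.

Let $\Gamma_0$ be the outermost open circuit surrounding the origin. Throughout, $N\to\infty$ through the integers, and
$$r=\sqrt{N/|K|}.$$

**Theorem 1 (droplet area).** There is $c_1=c_1(p,q)\in(0,\infty)$ such that
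$$\phi(|\mathrm{Int}\,\Gamma_0|=N)\sim c_1N^{-1/4}e^{-2\sqrt{|K|N}}.$$
Consequently $\phi(|\mathrm{Int}\,\Gamma_0|\ge N)\sim c_1|K|^{-1/2}N^{1/4}e^{-2\sqrt{|K|N}}$.

**Theorem 2 (finite supercritical clusters).** Let $\mathcal D_0$ be the cluster of a fixed vertex under $\phi^*$, and let $P_\infty=\phi^*(|\mathcal D_0|=\infty)$. There is $c_2=c_2(p,q)\in(0,\infty)$ such that
$$\phi^*(|\mathcal D_0|=N)\sim c_2N^{-1/4}e^{-2\sqrt{|K|N/P_\infty}}.$$
Equivalently, the number per site of clusters of size $N$ has prefactor $N^{-5/4}$.

For a compact set $G$, let $h_G(\theta)=\max_{z\in G}z\cdot\nu(\theta)$ be its support function and $\mathbf s(G)=\pi^{-1}\int h_G\,\nu\,d\theta$ its Steiner point.

**Theorem 3 (scaling limits).** Condition on $|\mathrm{Int}\,\Gamma_0|=N$, or on $|\mathrm{Int}\,\Gamma_0|\ge N$, and translate $\Gamma_0$ so that its Steiner point is $0$.

(a) The function $(h_{\Gamma_0}-r\xi)/\sqrt r$ converges in law, in the uniform norm, to the centred Gaussian process with covariance
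$$\frac1\pi\sum_{k\ge2}\frac{\cos k(\theta-\theta')}{k^2-1}-\frac1{2\pi}+\frac{\xi(\theta)\xi(\theta')}{2|K|}.\tag{1.1}$$

(b) Fix $\theta$, and let $y(x)=\max\{y:\ r\gamma(\theta)+x\tau(\theta)+y\nu(\theta)\in\Gamma_0\}$. Then, locally uniformly in $x$,
$$\frac{y(r^{2/3}x)-y(0)}{r^{1/3}}\ \Longrightarrow\ \frac{B(x)}{\sqrt{\rho(\theta)}}-\frac{x^2}{2\rho(\theta)},$$
where $B$ is a standard two-sided Brownian motion.

Let MFL be the length of the longest side of the convex hull of $\Gamma_0$. Let MLR be the largest distance from a vertex of $\Gamma_0$ to the boundary of this hull.

**Theorem 4 (Hammond's conjecture).** Under either conditioning, in probability,
$$\frac{\mathrm{MFL}}{r^{2/3}(\log r)^{1/3}}\to(8\max\rho)^{1/3},\qquad\frac{\mathrm{MLR}}{r^{1/3}(\log r)^{2/3}}\to\Big(\frac3{128\min\rho}\Big)^{1/3}.$$

### Previous results

For Bernoulli percolation, the exponential rate in Theorem 2 is due to Alexander, Chayes and Chayes [ACC], with a refinement in [A1]. For the random-cluster model, Alexander [A3] found the rate in Theorem 1, with an error in the exponent of order $N^{1/6}$ up to logarithms. The Ising counterparts are [DKS, IS]. These estimates are too coarse to detect a power of $N$. The exponent $5/4$ was predicted by field-theoretic methods in [LM]. Hryniv and Ioffe [HI] obtained sharp fixed-area asymptotics in a self-avoiding polygon model.

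Dobrushin and Hryniv proved Gaussian fluctuations for area-constrained interfaces with fixed endpoints, for random walks [DH1] and for the Ising model at very low temperature [DH2]. For the closed droplet, Alexander [A3] predicted Gaussian fluctuations of order $r^{1/2}$ and proved the upper bound $r^{2/3}(\log r)^{1/3}$.

Hammond [H1, H2, H3] determined MFL and MLR up to constant factors. D'Alimonte and Panis [DP] did the same for a random walk model. Concentration is Conjecture 1 of [H1], and the limit in Theorem 3(b) answers the question posed just after it.

### Method

We expand the probability of a cluster as a positive sum that factorises exactly at cut points, in all directions at once (§2). We then decompose a droplet canonically into eight arcs and eight junctions (§3). Each arc satisfies a local limit theorem for its displacement and area (§4). This reduces the closed droplet to a finite-dimensional Laplace integral (§5). Sections 6 and 7 treat local geometry and supercritical clusters.

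The expansion adapts an idea of Ott and Velenik [OV]. The cone-point argument follows Campanino, Ioffe and Velenik [CIV]. The varying tilt in §4 is in the spirit of [DH1, HI].

### Results used

Constants $c,C>0$ depend only on $p,q$ and on parameters already fixed. We use finite energy, positive association and the domain Markov property [G]. Let $\phi_F$ be the free measure on $\mathbb Z^2$ with the edge set $F$ deleted. It decreases stochastically in $F$, and for finite $F$ it is $\phi$ conditioned on $F$ being closed. We also use the following.

**(I1)** Connection probabilities decay exponentially, uniformly in boundary conditions [BD, A4]. The standard monotone coupling then gives mixing for every $\phi_F$: changing $F$, or conditioning on edges, at distance more than $k$ from an edge set $E$ changes the law on $E$ by at most $C|E|e^{-ck}$ in total variation.

**(I2)** If events $A,A'$ depend on edge sets $E,E'$, then
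$$\Big|\frac{\phi(A\cap A')}{\phi(A)\phi(A')}-1\Big|\le C\sum_{e\in E,\,e'\in E'}e^{-c\,d(e,e')}$$
whenever the right side is less than $1$ [A2].

**(I3)** $\xi$ is a norm, $\phi(0\leftrightarrow x)\le e^{-\xi(x)}$, and $\partial K$ is analytic with positive curvature [CIV, Theorem B].

**(I4)** $\phi(|\mathrm{Int}\,\Gamma_0|\ge N)=e^{-2|K|r+o(r)}$. Given this event, $\Gamma_0$ is within Hausdorff distance $\varepsilon r$ of a translate of $r\partial K$, except with probability $e^{-c(\varepsilon)r}$. See [A3] and [H1, Proposition 1].

## 2. Factorisation and mass gap

### Decorations

An *animal* is a finite connected subgraph $G$ of $\mathbb Z^2$. Let $|G|$ be its number of vertices and $W(G)$ the probability that it is an open cluster. For $v\in G$, let $E_v$ be the event that all edges at $v$ not belonging to $G$ are closed. Then
$$W(G)=\pi(G)\,\phi\Big(\bigcap_{v\in G}E_v\Big),$$
where $\pi(G)$ is the probability that all edges are open under the free measure on $G$.

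Order the vertices lexicographically and put $\kappa=(1-p)^4$. Define $f_{-1}(v)=0$, $f_0(v)=\kappa$, and
$$f_k(v)=\phi\big(E_v\mid E_u\text{ for all }u\in G\text{ with }u<v,\ |u-v|\le k\big),\qquad1\le k\le\infty.$$
By finite energy and positive association, $f_k$ increases in $k$. By (I1), $f_\infty-f_k\le Ce^{-ck}$.

A *decorated animal* is an animal with an integer radius $k_v\ge0$ at each vertex. Its weight is
$$W(G,k)=\pi(G)\prod_{v\in G}\big(f_{k_v}(v)-f_{k_v-1}(v)\big).$$
Summing over radii gives $W(G)$. Given $G$, the radii are independent, have uniform exponential tails, and each vanishes with probability at least $\kappa$. The *body* is the union of $G$ and the closed discs $D(v,k_v)$. Put $w=W/\kappa$.

**Lemma 2.1.** Join decorated animals $\sigma_j$ in a line or a ring. Assume that consecutive bodies meet only in one common vertex, lying in no disc of positive radius, and that all other pairs of bodies are disjoint. Then the union has
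$$w=\prod_jw(\sigma_j)\quad\text{for a line},\qquad W=\frac q{1+(q-1)\varpi}\prod_jw(\sigma_j)\quad\text{for a ring}.$$
Here $\varpi$ is the product over $j$ of the probability that the two joints of $\sigma_j$ are connected under the free measure on $\sigma_j$.

*Proof.* The factor at a joint is $\kappa$. Every other vertex factor depends only on the piece containing that vertex. The free measure factorises at cut vertices, so $\pi$ is multiplicative along a line. Identifying the two ends of a line multiplies its partition function by $\varpi+(1-\varpi)/q$ and leaves the all-open weight unchanged. ∎

### Chains and junctions

For $i\in\mathbb Z/8\mathbb Z$, let $Y_i$ be the closed cone of directions $[(i-1)\pi/4,(i+1)\pi/4]$. Put
$$O_i=Y_{i-1}\cap Y_i,\qquad\hat Y_i=Y_{i-1}\cup Y_i.$$
Then $\hat Y_i$ is the dual cone of the octant $O_i$. We write $v\pm Y$ for $(v-Y)\cup(v+Y)$.

A vertex $v$ of a decorated animal is a *$(Y,Y')$-point* if the body lies in $(v-Y)\cup(v+Y')$. When $Y'=Y$ we call it a *$Y$-point*.

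A *$Y$-chain* from $a$ to $b\ne a$ is a decorated animal containing $a,b$ whose body lies in $(a+Y)\cap(b-Y)$. Its displacement is $X=b-a$. It is *irreducible* if $a,b$ are its only $Y$-points. Cutting at all $Y$-points identifies $Y$-chains with finite sequences of irreducible ones, and $w$ is multiplicative.

Choose primitive vectors $d_i\in\mathbb Z^2$ with $d_i^\perp\in\operatorname{int}O_i$. Define $\theta_i$ by $\gamma(\theta_i)\in\mathbb R_+d_i$, and put $t_i=\gamma(\theta_i)^\perp$. By lattice symmetry, $\gamma(\theta)^\perp$ is the point of $\partial K$ with normal $\tau(\theta)$, and the Gauss map of $K$ preserves each open octant. Therefore:

- $\tau(\theta_i)\in\operatorname{int}O_i$, and $\tau(\theta)\in\operatorname{int}Y_i$ for $\theta\in[\theta_i,\theta_{i+1}]$;
- $t_i\cdot y>0$ for all $y\in\hat Y_i\setminus\{0\}$.

Call $t_i\cdot v$ the *level* of $v$. An *$i$-junction* is a $\hat Y_i$-chain from $a$ to $b$ such that:

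- $a$ has negative level and is its only $(Y_{i-1},\hat Y_i)$-point of negative level;
- $b$ has nonnegative level and is its only $(\hat Y_i,Y_i)$-point of nonnegative level.

In particular, it has no $O_i$-points other than possibly $a$ and $b$. The set of $i$-junctions is invariant under translation by $d_i$. It contains a suitably placed single edge, of positive weight.

### Cone points

**Lemma 2.2.** Let $Y$ be one of the cones $Y_i,O_i$, and let $\Theta$ be a compact set of directions in its interior. There are $R,c>0$ and a closed convex cone $Y'$ with $Y'\setminus\{0\}\subset\operatorname{int}Y$ such that the following holds.

Let $G$ be the cluster of $0$, and let $x$ be large with direction in $\Theta$. Call a vertex $v\in G\cap Y\cap(x-Y)$ *strong* if $G\subset v\pm Y$ and $G\setminus D(v,R)\subset v\pm Y'$. Then
$$\phi(x\in G,\ G\text{ has fewer than }c|x|\text{ strong vertices})\le e^{-\xi(x)-c|x|}.$$
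Moreover, $\phi(|G|\ge k)\le Ce^{-ck}$.

*Proof. Step 1: a skeleton.* Take $\varepsilon$ small and then $L$ large. Start from $x_0=0$. Let $V_j$ be the union of the $\xi$-balls of radius $(1+\varepsilon)L$ about $x_0,\dots,x_j$. Let $x_{j+1}$ be the lexicographically first vertex of $G\setminus V_j$, adjacent to $V_j$, from which an open path avoiding $V_j$ reaches $\xi$-distance $L$. Join it to the centre of an adjacent ball. Stop when there is no such vertex.

This gives a tree with $M$ edges, each of $\xi$-length in $[L,(1+2\varepsilon)L]$. Every vertex of $G$ is within $\xi$-distance $3L$ of a tree vertex.

There are at most $(CL^2)^M$ possible vertex sets. Each determines its own order, since $x_{j+1}$ is the first remaining vertex adjacent to $V_j$. The path from $x_j$ lies in a specified region of size $O(L^2)$, at distance at least $c\varepsilon L$ from all later regions. By (I2) and (I3), each vertex set has probability at most $(CL^2e^{-L})^M$. Hence
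$$\phi(M\ge k)\le e^{-(1-\varepsilon)Lk}.$$
This proves the volume bound. It also lets us assume that the tree has total length at most $(1+5\varepsilon)\xi(x)$.

*Step 2: coarse cone points.* Choose $t\in\partial K$ with $t\cdot x=\xi(x)$. The function $s(y)=\xi(y)-t\cdot y$ is nonnegative and subadditive. Let $y_0=0,\dots,y_m$ be the tree path to a vertex within $\xi$-distance $3L$ of $x$.

Let $\mu_j$ be the total length of the side branches at $y_j$, plus $s(y_{j+1}-y_j)$ if $j<m$. Then
$$\sum_j\mu_j\le5\varepsilon\xi(x)+3L\le7\varepsilon Lm.$$
Call $j$ good if $\sum_{k\in I}\mu_k\le\sqrt\varepsilon L|I|$ for every integer interval $I\ni j$. By the one-dimensional maximal inequality, at most $14\sqrt\varepsilon\,m$ indices are not good.

A good $j$ has no side branch. If $y$ is $y_k$ or lies on a side branch at $y_k$, where $k>j$, then
$$s(y-y_j)\le4\sqrt\varepsilon L(k-j),\qquad t\cdot(y-y_j)\ge L(k-j)/2.$$
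Since $\partial K$ is smooth, the direction of $y-y_j$ approaches that of $x$ uniformly as $\varepsilon\to0$. The same holds for $y_j-y$ when $k<j$.

Fix strictly nested convex cones $Y''\subset Y'\subset Y$ with $\Theta\subset\operatorname{int}Y''$. For small $\varepsilon$ and large $R$, each good $z=y_j$ satisfies
$$G\setminus D(z,R/4)\subset z\pm Y''.$$
Take $R'\gg R$. Keep $M'\ge c|x|$ of these points, at distance at least $R'$ from each other and from $0,x$.

*Step 3: surgery.* To operate at such a point $z$, let $\Lambda=z+[-R/2,R/2]^2$. Replace the part of $G$ induced on $\Lambda$ by the full lattice graph on $\Lambda\cap(z\pm Y)$. This graph is connected and meets every edge of $G$ leaving $\Lambda$. The result is an animal containing $0,x$ in which $z$ is strong.

The operation does not affect whether a vertex $v$ with $|v-z|\ge R'$ is strong, because $\Lambda\subset v\pm Y'$.

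Suppose $G$ has fewer than $k=\lceil\delta M'\rceil$ strong vertices, and operate at any $k$ of the chosen points. The resulting $G'$ has at most $Ck$ strong vertices, including all the sites of operation. So each $G'$ arises in at most $C^k$ ways. Finite energy gives $W(G')\ge c^kW(G)$. The total weight of such $G$ is therefore at most
$$C^k\binom{M'}k^{-1}\phi(0\leftrightarrow x)\le(C'\delta)^ke^{-\xi(x)}.$$
Choose $\delta$ small. ∎

**Lemma 2.3.** Let $S$ be a set of vertices of an animal $G$, with at most $Ck$ points in any disc of radius $k\ge1$. Fix $C_1$. Given $G$, with probability at least $1-Ce^{-c|S|}$, at least $c|S|$ points $v\in S$ satisfy
$$C_1k_u\le|u-v|\quad\text{for all vertices }u\in G.\tag{2.1}$$

*Proof.* The number of points spoiled by radii larger than $k_0$ is at most
$$\sum_uCk_u\mathbf 1\{k_u>\max(k_0,d(u,S)/C_1)\}.$$
For a small fixed $\lambda>0$, its exponential moment of order $\lambda$ is at most $\exp(Ce^{-ck_0}|S|)$. For large $k_0$, this number is thus below $|S|/2$, except with probability $e^{-c|S|}$.

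Condition on the large radii, and choose $c|S|$ unspoiled points at mutual distance more than $3C_1k_0$. Each satisfies (2.1) if the unrevealed radii within distance $C_1k_0$ all vanish. These events are independent and have probability bounded below. ∎

Strong vertices are totally ordered by $Y$, so the lemma applies to them. For large $C_1$, a strong vertex satisfying (2.1) is a $Y$-point.

**Proposition 2.4.** Let $t\in\partial K$ have its outer normal in $\operatorname{int}Y_i$. Summing over irreducible $Y_i$-chains from $0$,
$$\sum_\sigma w(\sigma)e^{t\cdot X}=1,\qquad\sum_\sigma w(\sigma)e^{t\cdot X+c|X|}\le C,\tag{2.2}$$
locally uniformly in $t$. Summing over $i$-junctions modulo $\mathbb Zd_i$,
$$\sum_Jw(J)e^{t_i\cdot X+c|X|}<\infty.\tag{2.3}$$

*Proof.* For directions of $X$ near the normal at $t$, Lemmas 2.2 and 2.3 bound the total weight at displacement $X$ by $Ce^{-\xi(X)-c|X|}$. For other directions, $\xi(X)-t\cdot X\ge c|X|$. This gives the exponential moment. The same argument with $O_i$ gives (2.3), since a junction has $O(|X|)$ placements modulo $\mathbb Zd_i$.

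Call the first sum $\Phi(t)$. For $t\in\operatorname{int}K$,
$$\sum_{k\ge1}\Phi(t)^k\le\kappa^{-1}\sum_xe^{t\cdot x-\xi(x)}<\infty.$$
Thus $\Phi\le1$ on $\partial K$.

If $\Phi(t)<1$, the exponential moment shows that chains of displacement $y$ have total weight at most $Ce^{-t\cdot y-c|y|}$. Let $x\to\infty$ in the normal direction. Outside weight $e^{-\xi(x)-c|x|}$, a decorated cluster joining $0$ to $x$ has two $Y_i$-points in $Y_i\cap(x-Y_i)$ at distance at least $c|x|$. Cut there, and bound the two end parts by (I3). This gives $\phi(0\leftrightarrow x)\le e^{-\xi(x)-c'|x|}$, contradicting the definition of $\xi$. ∎

## 3. Droplets are necklaces

We treat two types of *droplet* $(G,\Omega)$ in parallel. In the *outer* type, $\Omega$ is an inclusion-maximal interior of a circuit of the animal $G$. In the *inner* type, $\Omega$ is a bounded face of $G$. For either type, let
$$Z_N=\sum W(G),$$
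summed over translation classes of droplets with $|\Omega|=N$.

The *track* of a chain from $a$ to $b$ is its rightmost self-avoiding path from $a$ to $b$ in the outer type. In the inner type it is the walk from $a$ to $b$ along the left boundary of the chain. The track of a concatenation is the concatenation of the tracks.

The rays $\mathbb R_+d_i$ cut the plane into eight sectors. Fix $c_0$ so small that the discs $D_i=D(r\gamma(\theta_i),c_0r)$ are disjoint and each meets only its two adjacent sectors. A *necklace* is a cyclic sequence $J_0,\Sigma_0,\dots,J_7,\Sigma_7$ in which:

- $J_i$ is an $i$-junction from $a_i$ to $b_i$ with body in $D_i$;
- the *arc* $\Sigma_i$ is a $Y_i$-chain from $b_i$ to $a_{i+1}$.

**Lemma 3.1.** The union of a necklace determines the necklace. Its weight is
$$(q+O(e^{-cr}))\prod_iw(J_i)w(\Sigma_i).\tag{3.1}$$
It defines a droplet with $0\in\Omega$ and $|\Omega|=\frac12\oint x^\perp\cdot dx$, the integral being along the tracks.

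*Proof.* The body of $\Sigma_i$ lies in
$$\{x:\ t_i\cdot x\ge t_i\cdot b_i,\ \ t_{i+1}\cdot x\le t_{i+1}\cdot a_{i+1}\},$$
which is contained in the $i$th half-open sector. Apart from its endpoints, the body of $J_i$ lies strictly between the levels of $a_i$ and $b_i$. So Lemma 2.1 applies, with $\varpi\le\phi(b_0\leftrightarrow a_1)\le e^{-cr}$.

Every circuit either stays in one part or passes through all sixteen. The tracks therefore form the outermost circuit around $0$, or the boundary walk of the face containing $0$, according to the type.

Suppose a second necklace has the same union and $a_i'\ne a_i$. By symmetry assume $t_i\cdot a_i\le t_i\cdot a_i'<0$. Then $a_i'\in J_i$. Also $a_i'$ is a $(Y_{i-1},\hat Y_i)$-point of $\Sigma'_{i-1}\cup J_i'\cup\Sigma'_i$, which contains $J_i$. This contradicts the definition of a junction. Hence $a_i'=a_i$, and likewise $b_i'=b_i$. ∎

Call a total weight *negligible* if it is $O(e^{-(2|K|+c)r})$ for some $c>0$. By Lemma 2.2, droplets with $|G|>Cr$ are negligible when $C$ is large.

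**Proposition 3.2.** Fix $\eta>0$. Up to negligible weight, every decorated droplet with area $N$ and $|\mathbf s(G)|\le\sqrt r$ is a necklace within distance $\eta r$ of $r\partial K$, all of whose junctions and irreducible pieces have $|X|\le\eta r$.

*Proof.* Let $\mathcal A_\varepsilon$ be the $\varepsilon r$-neighbourhood of $r\partial K$.

*Step 1: confinement.* Assume $|G|\le Cr$ and translate so that $0\in\Omega$. Given that $G$ is a cluster, another cluster surrounds it with probability at most $e^{-cr}$. Otherwise $\Gamma_0\subset G$ and $|\mathrm{Int}\,\Gamma_0|\ge N$. There are at most $|G|$ choices of $\Omega$. By (I4), the total weight is therefore at most $e^{-2|K|r+o(r)}$. Also, up to negligible weight, $G$ contains a circuit of area at least $N$ in some $z+\mathcal A_\varepsilon$.

The existence of such a circuit around $0$ depends only on edges in $z+\mathcal A_\varepsilon$. Given these edges, (I1) bounds the probability of a path from there to the complement of $z+\mathcal A_{2\varepsilon}$ by $e^{-c\varepsilon r}$. A radius larger than $\varepsilon r$ is exponentially unlikely too.

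Now translate back. Since $|\mathbf s(G)|\le\sqrt r$, the centre of the annulus is $O(\varepsilon r)$. Renaming $\varepsilon$, we may assume that the body lies in $\mathcal A_\varepsilon$ and that $G$ winds around it. Here $\varepsilon>0$ is arbitrary and will be chosen last.

*Step 2: local cone points.* Fix $\theta$, a cone $Y\in\{Y_i,O_i\}$ with $\tau(\theta)\in\operatorname{int}Y$, and $\eta'>0$. We claim that there is $\zeta>0$ such that, up to negligible weight, some vertex $v$ within $\eta'r$ of $r\gamma(\theta)$ is a *local $Y$-point*. This means that the part of the body in $D(v,\zeta r)$ lies in $v\pm Y$.

Take the polygon with vertices $r\gamma(\theta+2\pi j/m)$, $0\le j<m$. Its $\xi$-perimeter is at least $(2|K|-Cm^{-2})r$. Close all edges of $\mathcal A_\varepsilon$ meeting the rays through its vertices. This costs a factor at most $e^{Cm\varepsilon r}$ and leaves $m$ distinct clusters, one crossing each sector. Let $G'$ be the one in the first sector.

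Explore these clusters successively, starting with $G'$. The unexplored configuration is always dominated by $\phi$, so the bounds (I3) for the crossings multiply. By Lemma 2.2, there is a further factor $e^{-cr/m}$ if $G'$ has fewer than $cr/m$ strong vertices. Put $\zeta=c'/m$, with $c'$ small. There is also such a factor if the first sector contains another cluster of diameter at least $\zeta r$. These constants do not depend on $m$.

The two bad cases thus have total weight at most
$$r^{C_m}\exp\{-(2|K|+c/m-C/m^2-Cm\varepsilon)r\}.$$
This is negligible if $m$ is large and then $\varepsilon$ is small.

Outside these cases, at least $cr/(2m)$ strong vertices $v$ of $G'$ are at distance at least $4\zeta r$ from the rays. Every other component of $G$ in the sector is attached to a ray, so $G\cap D(v,2\zeta r)\subset G'$. By Lemma 2.3, one such $v$ satisfies (2.1), except with exponentially small conditional probability. It is a local $Y$-point, which proves the claim.

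*Step 3: cutting.* Apply Step 2 finitely many times, with $\eta'\ll\eta$, and take $\varepsilon\ll\zeta$. We get local $O_i$-points $u_i$ just before and $v_i$ just after the ray $\mathbb R_+d_i$. We also get local $Y_i$-points with gaps smaller than $\eta r/2$ throughout the $i$th sector.

At distances larger than $\zeta r$, the cone conditions within the relevant sector hold automatically. Indeed, the body lies in $\mathcal A_\varepsilon$, and the chords of the corresponding arc of $\partial K$ point strictly inside the cone. Hence the $u_i,v_i$ cut the droplet into $O_i$-chains from $u_i$ to $v_i$ and $Y_i$-chains from $v_i$ to $u_{i+1}$.

In the chain from $u_i$ to $v_i$, let $a_i$ be the last $(Y_{i-1},\hat Y_i)$-point of negative level. Let $b_i$ be the first $(\hat Y_i,Y_i)$-point of nonnegative level. The part before $a_i$ is a $Y_{i-1}$-chain and the part after $b_i$ is a $Y_i$-chain, unless they are trivial. Attach them to the adjacent arcs.

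By convexity of the cones, a point of either kind for the middle part is also one for the whole chain from $u_i$ to $v_i$. So the middle part is a junction. The local $Y_i$-points bound the sizes of the irreducible pieces. ∎

## 4. One arc

Fix $i$. In suitably rotated lattice coordinates, $Y_i$ is either $\{|x_2|\le x_1\}$ or $\{x_1,x_2\ge0\}$. Define *time* and *height* by $(T,H)=(x_1,x_2)$ in the first case and $(T,H)=(x_1+x_2,x_2)$ in the second. These coordinates preserve oriented area.

For a chain started at $0$, write $(T,H)$ for its displacement and $S=\int T\,dH$ for the integral along its track. Then $|H|\le T$ and $|S|\le CT^2$. The signed area between the track and its chord is $A=S-TH/2$. We have $S\in\mathbb Z$ in the first case and $S\in H/2+\mathbb Z$ in the second. Call a pair $(x,A)$ of displacement and area *admissible* if it meets this condition.

### The optimal arc

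Near $\gamma([\theta_i,\theta_{i+1}])$, the curve $\partial K$ is a graph $H=g(T)$ with $g''>0$. If $z$ is its point at time $s$, then $z^\perp\cdot X=sH-g(s)T$. By (2.2),
$$P_s(\sigma)=w(\sigma)e^{sH-g(s)T}$$
is a probability law on irreducible chains, with uniform exponential tails. Differentiating its total mass twice gives
$$E_s[H-g'(s)T]=0,\qquad E_s[(H-g'(s)T)^2]=g''(s)E_sT.\tag{4.1}$$

Let $(x/r,A/r^2)$ range over a small neighbourhood of the chord and area of $\gamma([\theta_i,\theta_{i+1}])$. Put $\ell=T(x)$, $h=H(x)$ and $S_*=A+\ell h/2$. The function $\Lambda(\alpha,\beta)=\int_0^1g(\alpha+\beta u)\,du$ has positive definite Hessian. So the equation
$$\nabla\Lambda(\alpha,\beta)=(h/\ell,\ S_*/\ell^2)$$
determines $\alpha,\beta$ smoothly. Set
$$s(v)=\alpha+\beta v/\ell,\qquad m(v)=\int_0^vg'(s(v'))\,dv',\qquad V(v)=\int_0^vg''(s(v'))\,dv'.$$
The graph of $m$ over $[0,\ell]$ is an arc of a translate of $(\ell/\beta)\partial K$, with chord $x$ and area $A$. Its $\xi$-length is
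$$\alpha h+\beta S_*/\ell-\ell\Lambda(\alpha,\beta)=:rI_i(x/r,A/r^2),$$
where $I_i$ is smooth.

For admissible $(x,A)$, let $\mathcal Z(x,A)$ be the total $w$-weight of $Y_i$-chains from $0$ to $x$ with area $A$ whose irreducible pieces have $|X|\le\eta r$. Let $\mathbf Q$ be the corresponding probability law.

### The tilted process

For a piece starting at time $k$, put
$$p_k(\sigma)=w(\sigma)\exp\Big\{s(k)H+\frac{\beta S}\ell-\int_k^{k+T}g(s(v))\,dv\Big\}\mathbf 1\{|X|\le\eta r\}.$$
On its support,
$$\log\frac{p_k}{P_{s(k)}}=\frac\beta\ell\Big(S-\tfrac12g'(s(k))T^2\Big)+O(T^3/\ell^2),$$
which is $O(\eta T)$. For small $\eta$, the $p_k$ therefore have uniform exponential tails. Their total masses are
$$z_k=1+b(s(k))/\ell+O(\ell^{-2}),\qquad b(s)=\beta E_s\big[S-\tfrac12g'(s)T^2\big].$$
Expectations of polynomially bounded functions under $p_k/z_k$ and under $P_{s(k)}$ differ by $O(1/\ell)$.

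Under $\mathbf P$, draw pieces $\sigma_1,\sigma_2,\dots$ with these normalised kernels until time reaches or passes $\ell$. Let $(T_j,H_j)$ be the endpoint of $\sigma_j$. For the whole chain,
$$S=\sum_j\big(T_{j-1}H(\sigma_j)+S(\sigma_j)\big).$$
Put $\Pi=\prod_jz_{T_{j-1}}$, which is bounded above and below. Multiplying the kernels gives the exact identity
$$\mathcal Z(x,A)=e^{-rI_i}\,\mathbf E\big[\Pi;\ (T,H,S)=(\ell,h,S_*)\big].\tag{4.2}$$

We need three properties of $\mathbf P$. Limits are taken along sequences on which $(\ell/r,\alpha,\beta)$ converges, which suffices for uniformity.

*Law of large numbers.* Let $F$ be a smooth function of $s$, or a polynomially bounded function of a fixed number of consecutive pieces. Let $F_j$ be its value at step $j$. Then, for $0\le u\le1$,
$$\frac1\ell\sum_{j:\,T_{j-1}<u\ell}F_j\ \to\ \int_0^u\frac{E_{\alpha+\beta v}F}{E_{\alpha+\beta v}T}\,dv\quad\text{in probability}.\tag{4.3}$$
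Indeed, with $s=s(T_{j-1})$, the terms $F_j-T(\sigma_j)E_sF/E_sT$ have bounded second moments and conditional means $O(1/\ell)$. Their sum is therefore $O(\sqrt\ell)$ in $L^2$. In particular, $\Pi$ converges in probability to a constant $\Pi_*>0$, continuous in the parameters.

*Brownian approximation.* There is a coupling with a Brownian motion $B$ such that, except with probability $O(\ell^{-10})$, all pieces have diameter at most $\log^2\ell$ and
$$|H(z)-m(T(z))-B(V(T(z)))|\le\ell^{0.3}\quad\text{for every point }z\text{ of the chain}.\tag{4.4}$$
To see this, note that by (4.1) the sequence $H_j-m(T_j)$ is within $O(1)$ of a martingale. Its increments have bounded moments of all orders. Their conditional variances equal the conditional means of $V(T_j)-V(T_{j-1})$, up to $O(1/\ell)$.

Skorokhod embedding [HH, Theorem A.1] represents the martingale as $B(\varsigma_j)$. The increments of $\varsigma_j$ have those variances as conditional means, and have bounded moments. Burkholder's inequality gives $\max_j|\varsigma_j-V(T_j)|\le\ell^{0.55}$ with the required probability. The Brownian modulus of continuity then gives (4.4).

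Let $\Delta$ be the linear interpolation of $T_j\mapsto H_j-m(T_j)$, and put
$$\mathsf U=\big((H-h)/\ell^{1/2},\ (S-S_*)/\ell^{3/2}\big).$$
Summation by parts gives $S-S_*=\ell\Delta(\ell)-\int_0^\ell\Delta+o_{\mathbf P}(\ell^{3/2})$. Thus $\mathsf U$ converges, jointly with the rescaled path, to a centred Gaussian vector with covariance $\nabla^2\Lambda$.

*Hitting time $\ell$.* Condition on the process up to its first passage beyond $\ell-\ell^{1/4}$. The remaining steps can be coupled to independent $P_{\alpha+\beta}$-steps with failure probability $o(1)$. A single edge has duration $1$, so the renewal theorem applies. The event $\{T=\ell\}$ is therefore asymptotically independent of that past, and its probability tends to $1/E_{\alpha+\beta}T$.

### The local limit theorem

**Lemma 4.1.** Fix $\delta>0$ and an interval $I\subset[0,\ell]$ of length $\delta\ell$. Let $\mathcal G_I$ be generated by all the times $T_j$ and the pieces starting outside $I$. Outside a $\mathcal G_I$-event of probability $e^{-c\ell}$,
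$$\big|\mathbf E[e^{\mathrm i(aH+a'S)}\mid\mathcal G_I]\big|\le\exp\{-c\ell\min(1,a^2+\ell^2a'^2)\}\qquad(|a|,|a'|\le\pi).$$

*Proof.* Given the times, the pieces are independent. A piece starting at time $k$ contributes the phase $(a+ka')H+a'S$. We exhibit some irreducible pieces, all with zero radii.

For the first cone, take the vertical edges $\{1,2\}\times[0,1]$ and three successive horizontal edges at heights $(0,0,0)$, $(0,0,1)$ or $(0,1,0)$. These pieces have duration $3$ and $(H,S)=(0,0),(1,2),(0,-1)$.

For the quadrant, the two single edges have duration $1$ and $(H,S)=(0,0),(1,\frac12)$. The unit square with its top or its right side removed has duration $2$ and $(H,S)=(1,\frac32)$ or $(1,\frac12)$.

Except with probability $e^{-c\ell}$, each of these durations occurs at least $c\ell$ times in $I$. Write $\|\cdot\|$ for distance to $2\pi\mathbb Z$. The conditional characteristic function then has modulus at most $e^{-c\Xi}$, where
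$$\Xi=\ell a'^2+\sum_{k\in\mathcal K}\|a+(k+k_*)a'\|^2.$$
Here $\mathcal K\subset I\cap\mathbb Z$ has at least $c\ell$ elements, and $k_*$ is $2$ or $\frac12$.

Fix a small $c'$. If $|a'|\ge c'$, the first term suffices. If $|a|\ge4\ell|a'|$, every summand is at least $a^2/4$. Otherwise put $d=c'\min(1,\ell|a'|)$. The number of $k\in[0,\ell]$ with $\|a+(k+k_*)a'\|\le d$ is at most
$$(2+\ell|a'|)(1+2d/|a'|)\le2+7c'\ell\le|\mathcal K|/2.$$
Hence $\Xi\ge c\ell d^2$, which suffices because $|a|<4\ell|a'|$. ∎

**Proposition 4.2.** The following hold uniformly in admissible $(x,A)$.

(a) $\mathcal Z(x,A)=(\Psi_i+o(1))\,r^{-2}e^{-rI_i}$, where $\Psi_i$ is a positive continuous function of $(x/r,A/r^2)$.

(b) For $\mathcal E\in\mathcal G_I$, we have $\mathbf Q(\mathcal E)\le C\mathbf P(\mathcal E)+Ce^{-c\ell}$.

(c) Under $\mathbf Q$, the Hausdorff distance from the chain to the graph of $m$ exceeds $y\sqrt r$ with probability at most $Cy^{-4}$.

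(d) Let $\mathsf X$ depend only on the pieces starting before $(1-\delta)\ell$. Suppose that $(\mathsf X,\mathsf U)$ has a jointly Gaussian limit $(\mathsf X_\infty,\mathsf U_\infty)$ under $\mathbf P$. Then, under $\mathbf Q$, $\mathsf X$ converges to the law of $\mathsf X_\infty$ given $\mathsf U_\infty=0$.

*Proof.* For bounded $\mathcal G_I$-measurable $F$, Fourier inversion gives
$$\ell^2\,\mathbf E[F\Pi;\,T=\ell,\ \mathsf U=0]=\frac1{(2\pi)^2}\int\mathbf E[F\Pi e^{\mathrm iz\cdot\mathsf U};\,T=\ell]\,dz,$$
the integral being over $|z_1|\le\pi\ell^{1/2}$, $|z_2|\le\pi\ell^{3/2}$. This also holds for the quadrant, since $H=h$ forces $S-S_*\in\mathbb Z$.

Both $\Pi$ and $\{T=\ell\}$ are $\mathcal G_I$-measurable. By Lemma 4.1, the integrand is bounded by $C\mathbf E|F|\,e^{-c|z|^2}+Ce^{-c\ell}$.

For $F=1$, the three properties of $\mathbf P$ and dominated convergence show that the expression tends to
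$$\frac{\Pi_*}{2\pi\,E_{\alpha+\beta}T\,\sqrt{\det\nabla^2\Lambda}}.$$
With (4.2), this proves (a). Taking $F=\mathbf 1_{\mathcal E}$ proves (b). Taking $F$ to be a bounded continuous function of $\mathsf X$ proves (d).

For (c), apply (b) and (4.4) to the oscillation of $\Delta$ on each half of $[0,\ell]$, and to the longest duration. This gives the bound $Ce^{-cy^2}+C\ell^{-10}$ for $y\ge1$. It suffices because the distance is always $O(r)$. ∎

By (b) and (4.4), the oscillation of $\Delta/\sqrt r$ on $[(1-\delta)\ell,\ell]$ is small in $\mathbf Q$-probability when $\delta$ is small. Together with (d), this gives:

> **(4.5)** Under $\mathbf Q$, the path $\Delta(r\,\cdot)/\sqrt r$ converges to Brownian motion with clock $\lim V(r\,\cdot)/r$, conditioned to have final value zero and integral zero.

## 5. Closing the necklace: Theorems 1 and 3(a)

For each junction modulo $\mathbb Zd_i$, fix a representative within distance $O(|X|)$ of $0$. The *data* of a necklace of area $N$ are:

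- the representatives $J=(J_i)$;
- the integers $n_i$ for which the actual junctions are $J_i+n_id_i$;
- the areas $A_0,\dots,A_6$ of seven arcs.

Given $J$ and the $n_i$, each $A_i$ ranges over a coset of $\mathbb Z$. The total area determines $A_7$. This value is admissible, because closed lattice paths have integer area. Put
$$v=\big((n_i/r)_{0\le i\le7},\ (A_i/r^2)_{0\le i\le6}\big)\in\mathbb R^{15},\qquad\|J\|=\sum_i|X(J_i)|,$$
and let $v_*$ be the value corresponding to $\partial K$.

We restrict to $v$ in a small neighbourhood of $v_*$, and to junctions and pieces with $|X|\le\eta r$, where $\eta$ is smaller still. By Proposition 3.2, this loses negligible weight among droplets with $|\mathbf s(G)|\le\sqrt r$.

### The energy

Let $E_J(v)=\sum_iI_i$, and let $E(v)$ be the same quantity with each junction collapsed to the point $n_id_i$. Thus $E(v)$ is the $\xi$-length of a closed curve of area $|K|$ made of eight Wulff arcs. We claim that
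$$rE_J(v)=rE(v)-\sum_it_i\cdot X(J_i)+O\Big(\|J\|\big(|v-v_*|+\|J\|/r\big)\Big).\tag{5.1}$$

The energy is smooth in $v$ and in the rescaled endpoints and areas of the junctions. So it suffices to compute the first variation at $\partial K$. Since $\nabla\xi(\tau)=\gamma^\perp$, integration by parts on each arc gives
$$\delta\Big(\xi\text{-length}-\tfrac12\int x^\perp\cdot dx\Big)=\Big[\tfrac12x^\perp\cdot\delta x\Big]_{\rm start}^{\rm end}.$$
These boundary terms sum to $-\frac1{2r}\sum_it_i\cdot X(J_i)$. The junctions sweep rescaled area $\frac1{2r}\sum_it_i\cdot X(J_i)+O(\|J\|^2/r^2)$, which the arcs must give up. Adding the two contributions proves (5.1).

To find the Hessian of $E$, define
$$\mathcal Q(\psi)=\int_0^{2\pi}(\psi'^2-\psi^2)\,d\theta,\qquad\mathcal H=\Big\{\psi\in H^1(S^1):\ \int\psi\rho=0\Big\}.$$
The associated bilinear form satisfies $\mathcal Q(\psi,\xi)=-\int\psi\rho$, and $\mathcal Q(\xi)=-2|K|$. Given $\psi\in\mathcal H$, choose $a$ so that $\psi-a\xi$ has mean zero. Wirtinger's inequality gives
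$$0\le\mathcal Q(\psi-a\xi)=\mathcal Q(\psi)-2|K|a^2.$$
Hence $\mathcal Q\ge0$ on $\mathcal H$, with kernel spanned by $\cos$ and $\sin$.

Write the eight-arc curve as $(1+f(\theta))\gamma(\theta)$. Its area is $\frac12\int(1+f)^2\rho\xi$. Its velocity is $(1+f)\rho\tau+f'\gamma$. Since the Hessian of $\xi$ at $\tau$ is $\rho\,\nu\otimes\nu$, its length is
$$\int\Big((1+f)\rho\xi+\tfrac12\xi^2f'^2\Big)+O(|v-v_*|^3).$$
The area constraint and an integration by parts give
$$E(v)=2|K|+\tfrac12\mathcal Q\big(\mathcal L(v-v_*)\big)+O(|v-v_*|^3),\tag{5.2}$$
where $\mathcal L:\mathbb R^{15}\to\mathcal H$ is the derivative at $v_*$ of the normal displacement $\xi f$.

To first order, specifying $v$ amounts to specifying the eight values $\psi(\theta_i)$ and eight integrals $\int_{\theta_i}^{\theta_{i+1}}\psi\rho$ with sum zero. So $\mathcal L$ is injective, and
$$\mathcal H=\mathcal L(\mathbb R^{15})\oplus\bigoplus_i\mathcal H_i,\tag{5.3}$$
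where $\mathcal H_i$ consists of the functions in $\mathcal H$ supported on $[\theta_i,\theta_{i+1}]$.

This decomposition is $\mathcal Q$-orthogonal. Indeed, each arc moves by a translation and a dilation. So on each interval $\psi=\mathcal Lu$ is a combination of $\cos,\sin,\xi$, and $\psi''+\psi$ is a multiple of $\rho$.

Translates of $\partial K$ form a smooth two-dimensional manifold $\mathcal M$ through $v_*$. By Wulff's isoperimetric theorem, $E$ attains its minimum $2|K|$ on $\mathcal M$. By (5.2), its Hessian is positive transversally to $\mathcal M$. Thus, near $v_*$,
$$E(v)\ge2|K|+c\,d(v,\mathcal M)^2.\tag{5.4}$$

### Fluctuations within the arcs

On the $i$th arc, put $\mathsf c(\theta)=T(\tau(\theta))>0$. A height displacement $\Delta$ has normal component $-\mathsf c\Delta$. Along $r\partial K$ we have $g'=H(\tau)/T(\tau)$, so
$$dT=r\rho\,\mathsf c\,d\theta,\qquad dV=r\,d(g')=r\,\mathsf c^{-2}d\theta.\tag{5.5}$$

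By (4.5), the normal fluctuation divided by $\sqrt r$ converges to a centred Gaussian function $\psi_i$. It vanishes at the endpoints and satisfies $\int\psi_i\rho=0$. Since $\mathsf c''=-\mathsf c$, its squared Cameron–Martin norm is
$$\int\mathsf c^2\big((\psi/\mathsf c)'\big)^2d\theta=\mathcal Q(\psi).$$
Its Cameron–Martin space is therefore $(\mathcal H_i,\mathcal Q)$.

Write $v=v_*+u/\sqrt r$. For fixed $J$ and convergent $u$, the arcs are independent, and
$$(h_G-r\xi)/\sqrt r\ \Longrightarrow\ \psi^u:=\mathcal Lu+\sum_i\psi_i.\tag{5.6}$$
Here we used positive curvature: the maximum defining $h_G(\theta)$ is attained at an angle tending to $\theta$, so the support function and the normal displacement have the same limit. The same limit holds with the track in place of $G$.

### The Laplace sum

Let $\chi$ be a continuous probability density supported in the unit disc. Give each placed droplet the extra weight $\chi(\mathbf s(G)/\sqrt r)$. Summing this factor over lattice translates gives $r(1+o(1))$, uniformly in $G$. The total weight is thus $(1+o(1))rZ_N$. Call the normalised law $\mathbb P_N$.

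By (3.1) and Proposition 4.2(a), the data $(J,v)$ contribute
$$(q+o(1))\,r^{-16}e^{-rE_J(v)}\prod_i\big(w(J_i)\Psi_i\big)\;\mathbf Q_{J,v}\big[\chi(\mathbf s(G)/\sqrt r)\big],\tag{5.7}$$
where $\mathbf Q_{J,v}$ is the product law of the arcs. The allowed values of $u$ have density $r^{8/2}r^{7\cdot3/2}=r^{29/2}$.

To dominate the sum, take smooth coordinates $(u',u'')/\sqrt r\in\mathbb R^2\times\mathbb R^{13}$ for $v$. Choose them so that $\mathcal M=\{u''=0\}$ and $u'/\sqrt r$ is the translation vector on $\mathcal M$. Then $\mathbf s(G)/\sqrt r$ differs from $u'$ by at most a constant times the sum of $|u''|$, $\|J\|$ and the rescaled deviations of the arcs. Proposition 4.2(c) bounds the last factor of (5.7) by
$$C(1+|u''|+\|J\|)^4(1+|u'|)^{-4}.$$
By (5.1) and (5.4), the contribution (5.7) divided by $r^{-16}e^{-2|K|r}$ is therefore at most
$$Ce^{-c|u''|^2}(1+|u'|)^{-4}\prod_iw(J_i)e^{t_i\cdot X(J_i)+\delta|X(J_i)|}.$$
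Here $\delta$ is as small as we wish, if the neighbourhood and $\eta$ are small. This bound is integrable in $u$, and summable in $J$ by (2.3).

Dominated convergence now gives
$$r^{5/2}e^{2|K|r}Z_N\ \to\ q\prod_i\Big(\Psi_i\sum_{J_i}w(J_i)e^{t_i\cdot X(J_i)}\Big)\int_{\mathbb R^{15}}e^{-\mathcal Q(\mathcal Lu)/2}\,\mathbb E\,\chi\Big(\frac1\pi\int\psi^u\nu\Big)\,du,$$
with the $\Psi_i$ evaluated at $v_*$. In the two kernel directions of $\mathcal Q$, the factor $\chi$ integrates to a constant. What remains is a nondegenerate Gaussian integral. So, for each type of droplet, there is $c_*\in(0,\infty)$ with
$$Z_N\sim c_*N^{-5/4}e^{-2\sqrt{|K|N}}.\tag{5.8}$$

The same argument proves the following.

> **(5.9)** Up to $o(1)$ in total variation, $\mathbb P_N$ is the law of a necklace with tight data $(J,u)$, whose arcs are conditionally independent with laws $\mathbf Q$.

**Proof of Theorem 1.** Take the outer type, and discard droplets with $|G|>Cr$. Each class has $N+O(r)$ translates with $0\in\Omega$. Given that such a $G$ is a cluster, $\partial\Omega=\Gamma_0$ unless another cluster surrounds $G$. This has probability $O(e^{-cr})$. Hence $\phi(|\mathrm{Int}\,\Gamma_0|=N)\sim NZ_N$. Summation gives the tail estimate. ∎

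This proof also shows that, modulo translations, the law conditioned on area $N$ is within $o(1)$ of $\mathbb P_N$ in total variation. Conditioned on area at least $N$, the excess area is $O(\sqrt N)$ in probability, which changes $r$ by $O(1)$. It therefore suffices to prove Theorems 3 and 4 under $\mathbb P_N$.

**Proof of Theorem 3(a).** Centring at the Steiner point removes the first harmonics from (5.6). Insert a bounded continuous function of the centred field into the Laplace sum. By (5.3), the limit is the centred Gaussian process whose Cameron–Martin space consists of the functions in $\mathcal H$ without first harmonics, with squared norm $\mathcal Q$.

On functions without first harmonics, $\mathcal Q$ has reproducing kernel
$$\sum_{k\ne\pm1}\frac{e^{\mathrm ik(\theta-\theta')}}{2\pi(k^2-1)}.$$
The space $\mathcal H$ is the $\mathcal Q$-orthogonal complement of $\xi$. Restricting to it subtracts $\xi(\theta)\xi(\theta')/\mathcal Q(\xi)$, which gives (1.1). ∎

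## 6. Local geometry: Theorems 3(b) and 4

Take bounded data $(J,u)$ and consider the $i$th arc under $\mathbf P$. For $\theta$ in a compact subset of $(\theta_i,\theta_{i+1})$, use coordinates $r\gamma(\theta)+x\tau(\theta)+y\nu(\theta)$. With probability tending to one, simultaneously for these $\theta$, all points of the arc with $|x|\le r^{2/3}\log r$ satisfy
$$y=\mathrm{const}_\theta-\frac{x^2}{2r\rho(\theta)}+\frac{B_\theta(x)}{\sqrt{\rho(\theta)}}+O(r^{0.3}).\tag{6.1}$$
Each $B_\theta$ is a standard two-sided Brownian motion formed from increments of $B$. Disjoint windows use independent increments.

To verify (6.1), note that the graph of $m$ is an arc of $z_0+r'\partial K$ with $|z_0|+|r'-r|=O(\sqrt r)$. In the window it equals the stated parabola, up to a constant and an error $r^{1/6+o(1)}$. By (4.4), the chain is displaced from this graph by $B(V(T))+O(r^{0.3})$ in height. This changes $y$ by $-\mathsf c$ times that amount, and changes $x$ by at most $r^{1/2+o(1)}$. By (5.5),
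$$V(T)=V_\theta+x/(\rho\mathsf c^2)+O(r^{1/2+o(1)})$$
for a deterministic $V_\theta$. The Brownian modulus of continuity gives (6.1).

We may use two different choices of the $d_i$, for example the orbits of $(2,1)$ and $(3,1)$ under the lattice symmetries. Compact subsets of the resulting open arcs cover the circle, so junctions need no separate treatment.

**Proof of Theorem 3(b).** By (6.1), the rescaled window has the claimed limit under $\mathbf P$. It is asymptotically independent of $\mathsf U$, since it uses Brownian increments over a time $o(r)$. Proposition 4.2(d) and (5.9) transfer the limit to $\mathbb P_N$. Recentring moves the window by $O(\sqrt r)=o(r^{2/3})$, which does not affect the limit. ∎

**Proof of Theorem 4.** Put
$$\lambda=r^{2/3}(\log r)^{1/3},\qquad\mu=\lambda^2/r=r^{1/3}(\log r)^{2/3}.$$
Take a grid of angles with spacing $\lambda/r$. At each, consider the part of the circuit near $r\gamma(\theta)$ with $|x|\le M\lambda$, where $M$ is a large constant. Rescale $x$ by $\lambda$ and $y$ by $\mu$. Up to a constant and $o(1)$, (6.1) becomes
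$$y=-\frac{x^2}{2\rho}+\frac{B(x)}{\sqrt{\rho\log r}}.$$
By Schilder's theorem, this has large deviations at speed $\log r$ with rate
$$\mathcal J_\rho(y)=\frac\rho2\int_{-M}^Mf'(x)^2\,dx,\qquad f(x)=y(x)+\frac{x^2}{2\rho}.$$

There are $r^{1/3+o(1)}$ windows, and every fixed angular interval contains $r^{1/3+o(1)}$ disjoint ones. A union bound and independence give the following, with probability tending to one, for each $\delta>0$.

- **(U)** In every window, the circuit is within vertical distance $\delta$ of the graph of some $y$ with $\mathcal J_{\rho(\theta)}(y)\le\frac13+\delta$.
- **(L)** Given $\theta_0$ and $y_0$ with $\mathcal J_{\rho(\theta_0)}(y_0)<\frac13$, in some window the circuit is within $\delta$ of a vertical translate of the graph of $y_0$.

These statements pass from $\mathbf P$ to $\mathbb P_N$ by Proposition 4.2(b) and (5.9).

*Facets fit in windows.* By (U), the rescaled circuit has oscillation $O(1)$ on any fixed central interval of a window, with a bound independent of $M$. A supporting line through a central point therefore has rescaled slope $O(1)$. So its normal angle is within $O(\mu/\lambda)=O(\lambda/r)$ of $\theta$.

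Apply this at both ends of a facet. Their angles differ by $O(\lambda/r)$, so the facet has length at most $M_0\lambda$, with $M_0$ independent of $M$. Take $M\gg M_0+\max\rho$.

*Facet length.* Consider a facet of rescaled length $L$ and midpoint $\bar x$, and take $y,f$ from (U). Over the facet, $y$ is at most $2\delta$ above its chord. Integrating,
$$\frac{L^3}{12\rho}-2\delta L\le\int(\text{chord of }f-f)=\int(x-\bar x)f'\le\Big(\frac{L^3}{12}\Big)^{1/2}\|f'\|_2.$$
Since $\|f'\|_2^2\le(\frac23+2\delta)/\rho$, we get $L^3\le8\rho+o_\delta(1)$.

Conversely, take $\rho=\max\rho$ and $L^3<8\rho$. Define
$$y_0(x)=\begin{cases}-L^2/(8\rho)-\varepsilon(L/2-|x|),&|x|\le L/2,\\-x^2/(2\rho),&|x|>L/2.\end{cases}$$
Then $\mathcal J_\rho(y_0)=L^3/(24\rho)+O(\varepsilon)<\frac13$ for small $\varepsilon$. In the window given by (L), the circuit over $|x|<L/2-2\delta/\varepsilon$ lies strictly below one of its chords. One facet therefore spans this interval. Letting $\delta\to0$ proves the first limit.

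*Roughness.* Suppose a point is at rescaled vertical distance $D$ below a facet, and at horizontal distances $a,b$ from its ends. By (U) and Cauchy–Schwarz,
$$D-2\delta+\frac{ab}{2\rho}\le\Big(\frac{ab}{a+b}\Big)^{1/2}\|f'\|_2.$$
With $s=\sqrt{ab}$ we have $ab/(a+b)\le s/2$. Hence
$$D\le\max_{s>0}\Big(\sqrt{\frac s{3\rho}}-\frac{s^2}{2\rho}\Big)+o_\delta(1)=\Big(\frac3{128\rho}\Big)^{1/3}+o_\delta(1),$$
the maximum being attained at $s=(\rho/12)^{1/3}$.

Conversely, take $\rho=\min\rho$ and this $s$. Apply (L) with $f(x)=-k(s-|x|)_+$, where $\rho k^2s<\frac13$. The central point lies at least $ks-s^2/(2\rho)-2\delta$ below a chord. This approaches the maximum above as $\rho k^2s\uparrow\frac13$ and $\delta\downarrow0$.

The hull contains the triangle spanned by that chord and the origin. Since $\mu=o(\lambda)$, the distance from the central point to the boundary of this triangle is asymptotic to the vertical gap. This proves the second limit. ∎

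## 7. Finite supercritical clusters: Theorem 2

Identify dual vertices with unit squares. Finite dual clusters correspond bijectively to inner droplets $(G,\Omega)$ for which $G$ is an open cluster. The dual cluster $\mathcal D$ consists of the squares of $\Omega$ not enclosed by an open circuit lying in the open set $\Omega$. Given $G$, the configuration in $\Omega$ has the free law, which we call $\phi^\Omega$. Therefore
$$\phi^*(|\mathcal D_0|=N)=N\sum_{(G,\Omega)}W(G)\,\phi^\Omega(|\mathcal D|=N),\tag{7.1}$$
summed over translation classes.

By Lemma 2.2, we may assume $|G|\le C_2\sqrt N$, at the cost of an error $e^{-C_3\sqrt N}$ with $C_3$ arbitrarily large. Then $A=|\Omega|$ lies in $[N,CN]$.

Write $|\mathcal D|=A-\mathsf Y$, where $\mathsf Y=\sum_f\mathsf Y_f$ and $\mathsf Y_f$ indicates that the square $f$ is enclosed. These variables are increasing. By (I1) they have local approximations with exponentially small error, and their covariances decay exponentially, uniformly in $\Omega$. Below, $E$ denotes expectation under $\phi^\Omega$.

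**Step 1: the mean.** We have
$$E|\mathcal D|=P_\infty A+\mathsf b(\Omega),\qquad\mathsf b(\Omega)=\sum_{f\subset\Omega}b_f,\qquad b_f=\phi^\Omega(\mathsf Y_f=0)-P_\infty.$$
By monotonicity and (I1), $0\le b_f\le Ce^{-c\,d(f,G)}$. Hence $0\le\mathsf b\le C\sqrt N$.

We claim that $\mathsf b/\sqrt A$ converges to a constant in $\mathbb P_A$-probability. Define $b_f^R$ like $b_f$, but deleting from $\mathbb Z^2$ only those edges not contained in $\Omega$ that are within distance $R$ of $f$. By (I1),
$$\sum_f|b_f-b_f^R|\le Ce^{-cR}|G|.$$
Also $b_f^R=0$ when $d(f,G)>R+2$.

In a necklace, assign each remaining square near an arc to the piece whose time interval contains its centre. Apart from $o(\sqrt A)$ terms near the junctions, $\sum_fb_f^R$ becomes a sum along the arcs of a polynomially bounded function of $O(R)$ consecutive pieces. Apply (4.3) to each half of each arc, and transfer it by Proposition 4.2(b) and (5.9). Thus $A^{-1/2}\sum_fb_f^R$ converges in probability to a constant. Letting $R\to\infty$ proves the claim.

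**Step 2: a Gaussian upper tail.** We argue as in the proof of Janson's inequality [J]. On $\{\mathsf Y_f=1\}$, let $G_f$ be the innermost cluster enclosing $f$, and let $F_f$ be the number of squares it encloses. By (I1), $E[\mathsf Y_fF_f]\le C$.

Given $G_f$, the configuration in its unbounded face is free, hence dominated by $\phi^\Omega$. Moreover, $\mathsf Y$ is at most $F_f$ plus the number of squares enclosed by that exterior configuration. So, for $z\ge0$,
$$E[\mathsf Y_fe^{-z\mathsf Y}]\ge E[\mathsf Y_fe^{-zF_f}]\,Ee^{-z\mathsf Y}\ge(E\mathsf Y_f-Cz)\,Ee^{-z\mathsf Y}.$$
Summing over $f$ and integrating in $z$ gives $Ee^{-z(\mathsf Y-E\mathsf Y)}\le e^{Cz^2A}$. Hence
$$\phi^\Omega\big(|\mathcal D|\ge E|\mathcal D|+y\sqrt A\big)\le e^{-cy^2}\qquad(y\ge0).\tag{7.2}$$

**Step 3: smoothing.** We extract a Bernoulli part, as in [DM]. Consider the squares of $\Omega$ in a sublattice of spacing $3$ whose distance from $G$ exceeds a large constant. Call such a square $f$ *switchable* if:

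- its left, bottom and right sides are open;
- the eight edges leaving its corners are closed;
- no open circuit in $\Omega$ other than $\partial f$ encloses it.

By finite energy and (I1), each is switchable with probability at least $c$, and these events have exponentially decaying covariances. Their number $M$ therefore satisfies $\phi^\Omega(M<cA)\le C/A$.

Changing the top side of a switchable square does not change the set of switchable squares. It affects $\mathcal D$ only by adding or removing that square. Given this set and all other edges, the top sides are independent and open with probability $p$. So $|\mathcal D|$ is conditionally a constant plus a variable $\mathsf B\sim\mathrm{Bin}(M,1-p)$.

The binomial law satisfies
$$|P(\mathsf B=k+1)-P(\mathsf B=k)|\le C/M,\qquad P(\mathsf B=k)\le CM^{-1/2}P(\mathsf B\ge k-\sqrt M).$$
The second bound follows from unimodality if $k-\sqrt M$ exceeds the mode, and from $P(\mathsf B=k)\le CM^{-1/2}$ otherwise. Using $\min(a,b)\le\sqrt{ab}$ for the contribution of $\{M<cA\}$, we obtain
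$$\big|\phi^\Omega(|\mathcal D|=k+1)-\phi^\Omega(|\mathcal D|=k)\big|\le C/A,\tag{7.3}$$
$$\phi^\Omega(|\mathcal D|=k)\le CA^{-1/2}\,\phi^\Omega\big(|\mathcal D|\ge k-\sqrt A\big)^{1/2}.\tag{7.4}$$

**Step 4: a local central limit theorem.** Put $r_A=\sqrt{A/|K|}$. Under $\mathbb P_A$, with probability tending to one, $G$ lies within $o(r_A)$ of $r_A\partial K$. Fix a sequence of such droplets.

By (I1), the variables $\mathsf Y_f$ with $f\subset(1-\varepsilon)r_AK$ can be coupled to their stationary counterparts under $\phi$, with exponentially small failure probability. The stationary field is associated, bounded and has summable covariances. So Newman's central limit theorem [N] applies to its sum. The remaining squares contribute variance at most $C\varepsilon A$. Letting $\varepsilon\to0$,
$$(|\mathcal D|-E|\mathcal D|)/\sqrt A\Longrightarrow\mathcal N(0,\sigma_*^2)$$
for a constant $\sigma_*$.

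By (7.3) and (7.4), the rescaled point probabilities are bounded and asymptotically equicontinuous. Hence $\sigma_*>0$, and they converge locally uniformly to the Gaussian density.

**Step 5: summation.** Put $A_*=\lfloor N/P_\infty\rfloor$ and write $A=A_*+x\sqrt N$. By (5.8), for fixed $x$,
$$Z_A/Z_{A_*}\to e^{-x\sqrt{|K|P_\infty}}.$$
For $N\le A\le CN$, this ratio is at most $Ce^{-cx}$ when $x\ge0$, and at most $Ce^{C|x|}$ when $x\le0$.

By Steps 1 and 4, $\sqrt N\,\phi^\Omega(|\mathcal D|=N)$ converges in $\mathbb P_A$-probability to $\varphi(x)$, where $\varphi$ is a fixed positive multiple of a Gaussian density. By (7.2), (7.4) and $\mathsf b\le C\sqrt N$, it is at most $C$ when $x\ge0$, and at most $Ce^{-cx^2}$ when $x\le0$.

Dominated convergence in (7.1) yields
$$\phi^*(|\mathcal D_0|=N)\sim NZ_{A_*}\int_{\mathbb R}e^{-x\sqrt{|K|P_\infty}}\varphi(x)\,dx.$$
The integral is finite and positive, so (5.8) gives Theorem 2. ∎
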